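\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Anosov Actions with Constant Lyapunov Exponents and the Katok--Spatzier Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth, cone transitive Anosov actions of $\R^k$ on arbitrary closed manifolds whose compact orbits all have the same Lyapunov exponents. We prove that such an action is smoothly algebraic on a finite cover, or else fibers smoothly over an Anosov flow on an orbifold. Thus an action without rank one factors is algebraic if and only if its periodic exponents agree. Multiplicities, resonances, opposite exponents and Jordan blocks are all allowed. The main new step constructs a smooth factor from a Lyapunov hyperplane whose derivatives are unbounded. As an application, exponentially mixing volume preserving totally Anosov actions are algebraic.
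\end{abstract}

\maketitle

\section{Introduction}

An Anosov flow can be perturbed in many ways. An Anosov action of a higher rank abelian group is expected to have no such freedom unless it inherits it from a flow. This paper shows that, in the absence of such a flow, the only possible obstruction to an algebraic model is a difference between the Lyapunov exponents of two compact orbits.

Throughout, $X$ is a closed connected manifold, $A=\R^k$, and smooth means $C^\infty$. Actions of $\R^k\times\Z^\ell$ are included by passing to their suspensions.

\begin{definition}
A smooth, locally free action $A\curvearrowright X$ is \emph{Anosov} if some $a\in A$ is normally hyperbolic to the orbit foliation $\mc O$. It is \emph{totally Anosov} if such elements are dense in $A$. It is \emph{cone transitive} if some open cone, whose closure minus the origin consists of Anosov elements, has a dense orbit.
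\end{definition}

\begin{definition}
A \emph{continuous rank one factor} is a continuous map $\pi$ of $X$ onto a compact metric space $Y$, together with a flow $\phi_t$ on $Y$ and a functional $\sigma\in A^*$, such that $\pi(a\cdot x)=\phi_{\sigma(a)}\pi(x)$ and $Y$ is not a single orbit. The factor is \emph{smooth} if $Y$ is a closed orbifold, $\pi$ is a smooth submersion and $\phi_t$ is a smooth Anosov flow.
\end{definition}

Circle factors are excluded because every suspension has one. Allowing orbifolds is one of the two conventions proposed in \cite{SV}.

\begin{definition}
An action is \emph{algebraic} if it is smoothly conjugate to an action on $\Gamma\backslash G/M$ by right translations commuting with $M$. Here $G$ is a Lie group, $\Gamma$ a cocompact lattice and $M$ a compact subgroup.
\end{definition}

Katok and Spatzier conjectured that Anosov actions without rank one factors are algebraic. Vinhage \cite{Vi} disproved this by time changes which make the Lyapunov exponents differ from one compact orbit to another. The following version remains open.

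\begin{conjecture}[Katok--Spatzier, as revised in \cite{SV,Vi}]\label{conj}
A cone transitive, totally Anosov action without smooth rank one factors is algebraic on a finite cover.
\end{conjecture}

For $\Z^k$-actions on nilmanifolds, rigidity was proved by Fisher, Kalinin and Spatzier \cite{FKS} and, with a single Anosov element, by Rodriguez Hertz and Wang \cite{RHW}. On general manifolds, Kalinin and Sadovskaya \cite{KSa06,KSa07} and Damjanovi\'c and Xu \cite{DX} treated $\Z^k$-actions with no negatively proportional exponents, under non-resonance or integrability conditions. Building on \cite{KSp}, Spatzier and Vinhage \cite{SV} proved Conjecture~\ref{conj} when the coarse Lyapunov foliations are one-dimensional. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} allowed higher dimensions, assuming an invariant volume, invariant conformal structures on the Oseledets bundles, and transitivity of the Lyapunov hyperplanes.

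In \cite{KSp,SV,DSVX} each Lyapunov hyperplane acts with bounded derivatives along its foliation. This fails even for algebraic actions once there are Jordan blocks. We work with a condition that every algebraic action satisfies.

If $p$ has compact orbit, its stabilizer is a lattice in $A$ acting linearly on $T_pX$. The logarithms of the moduli of the joint eigenvalues extend to functionals on $A$, the \emph{Lyapunov exponents at $p$}.

\begin{definition}
An action has \emph{constant exponents} if the Lyapunov exponents, counted with multiplicity, are the same on all compact orbits.
\end{definition}

\begin{theorem}[Main Theorem]\label{thm:main}
A smooth, cone transitive Anosov action of $\R^k$ with constant exponents has a smooth rank one factor or is algebraic on a finite cover.
\end{theorem}

\begin{corollary}[Characterization of algebraic actions]\label{cor:iff}
A smooth, cone transitive Anosov action without smooth rank one factors is algebraic on a finite cover if and only if it has constant exponents.
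\end{corollary}

Compared with earlier work:
\begin{itemize}
\item One Anosov element suffices, and no invariant measure or geometric structure is assumed.
\item The exponents may have any multiplicities, proportionalities, resonances and Jordan blocks.
\item No transitivity of hyperplanes is assumed. A smooth factor is constructed even when the hyperplane has unbounded derivatives.
\end{itemize}

\begin{remark}
We do not prove Conjecture~\ref{conj} in full. Theorem~\ref{thm:main} shows that it is equivalent to the following statement: a cone transitive, totally Anosov action with two compact orbits of different exponents has a smooth rank one factor. This is known for Cartan actions \cite{SV}, and we leave it open in general.
\end{remark}

Constancy of the exponents can often be deduced. For a totally Anosov action, write $E^\alpha$ for the coarse Lyapunov bundle of a weight $\alpha$, and call $\ker\alpha$ a \emph{wall}. Say that the action has \emph{unipotent walls} if each $E^\alpha$ has a continuous $A$-invariant flag whose quotients carry continuous metrics preserved by $\ker\alpha$. The metrics used in \cite{SV,DSVX} correspond to flags of length one.

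\begin{corollary}[Unipotent walls]\label{cor:unip}
A smooth, cone transitive, totally Anosov action with unipotent walls and no continuous rank one factor is algebraic on a finite cover.
\end{corollary}

The next result has no further hypothesis on the derivative.

\begin{corollary}[Exponential mixing]\label{cor:mix}
Suppose that a smooth, totally Anosov action preserves a smooth volume, and that each wall contains an element which is exponentially mixing for Lipschitz functions. Then the action is algebraic on a finite cover.
\end{corollary}

\section{Summary and structure of the paper}

Until Section~\ref{sec:app}, the action satisfies the hypotheses of Theorem~\ref{thm:main}.

\subsection{Parts 1 and 2: tools and examples}
We show that the derivative is triangular with conformal diagonal blocks, so that the action is totally Anosov. This adapts results of Kalinin \cite{Ka11}, DeWitt and Gogolev \cite{DG}, and Kalinin and Sadovskaya \cite{KSa13}. We then set up normal forms. To each wall $H$ we attach the largest continuous factor $\pi_H:X\to Y_H$ on which $H$ acts trivially.

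\subsection{Part 3: rank one factors}

\begin{theorem}\label{thm:factor}
If $\pi_H$ is not constant along some coarse Lyapunov leaf, then the action has a smooth rank one factor on which $H$ acts trivially.
\end{theorem}

In normal form coordinates, $H$ acts between leaves by triangular polynomial maps. When these maps are bounded, one takes their limits, as in \cite{KS97}. Ours are unbounded. We show, one block at a time, that they are bounded modulo polynomial symmetries of $\pi_H$. It follows that the level sets of $\pi_H$ are linear in suitable coordinates. The idea that unbounded symmetries produce foliations appears, in another setting, in \cite{Ze}.

\subsection{Part 4: a homogeneous structure}

\begin{theorem}\label{thm:hom}
If, for every wall $H$, the map $\pi_H$ is constant along all coarse Lyapunov leaves, then the action is algebraic on a finite cover.
\end{theorem}

We prove that all continuous invariant tensors are smooth. A minimal invariant bundle of frames, in the spirit of \cite{Zi,BL,DSVX}, is then a homogeneous space. Its structure group may have a unipotent part, which we remove using theorems of Auslander and Margulis.

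\subsection{Proof locations}
Theorem~\ref{thm:factor} is proved in Section~\ref{sec:factor} and Theorem~\ref{thm:hom} in Section~\ref{sec:lie}. Together they give Theorem~\ref{thm:main}. The corollaries are proved in Section~\ref{sec:app}.

\part{Preliminaries}

\section{The derivative cocycle}

\subsection{Standard facts}
We use local product structure, shadowing and the spectral decomposition for Anosov actions; see \cite[Section 4]{SV} and \cite[Section 3]{Vi}. Points with compact orbit are called \emph{periodic}. They are dense, and every point fixed by an Anosov element is periodic. The points homoclinic to a given compact orbit are dense. A typical Anosov element $a$ is transitive. For such $a$, we call a point \emph{generic} if its forward and backward $a$-orbits are dense. These facts persist on connected finite covers.

An object is \emph{uniformly smooth} along a foliation if its leafwise derivatives of all orders exist and are continuous. Journ\'e's theorem \cite{Jo} says that a function which is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth, with bounds depending only on the leafwise data.

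\begin{lemma}\label{lem:J}
Let $\Sigma\subset X$ be a topological submanifold which is locally the product of two foliations. Suppose that their leaves are uniformly smooth submanifolds of $X$ with linearly independent tangent spaces. Then $\Sigma$ is smooth.
\end{lemma}

\begin{proof}
In a chart, project $\Sigma$ linearly onto the sum of the two tangent spaces at a point. Nearby points of $\Sigma$ are joined by two legs almost parallel to these spaces, so the projection is locally injective. By invariance of domain $\Sigma$ is a graph. Apply Journ\'e's theorem to the graphing function.
\end{proof}

\subsection{Tame bundles}

\begin{definition}
A continuous vector bundle over $X$ with a linear $A$-action is \emph{tame} if it has a continuous invariant flag, with continuous metrics on the quotients, such that $a$ acts on each quotient as $e^{\lambda(a)}$ times an isometry. The functionals $\lambda$ are its \emph{weights}. It is \emph{pure} if there is only one weight.
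\end{definition}

Tameness is preserved by tensor operations, extensions and twisting by characters. On a pure bundle of weight $\lambda$, the norm of $e^{-\lambda(a)}a$ grows at most polynomially. The usual geometric series therefore splits a tame bundle uniquely into pure bundles of distinct weights. This splitting is dominated, so it is H\"older if the bundle and the action are smooth. In that case the summands are fiber bunched. They have stable and unstable holonomies, which are H\"older along leaves, continuous, and $A$-equivariant by uniqueness \cite[Section 4]{KSa13}.

Looking at the first quotient in which a vector is nonzero shows that
\begin{equation}\label{eq:distal}
\inf_{a\in A}\|a\cdot w\|>0\quad\text{for every $w\neq0$ in a pure bundle of weight $0$.}
\end{equation}

\begin{lemma}\label{lem:hol}
Let $a$ contract an invariant foliation $W$, and let $\bU$ be pure of weight $0$. Let $I_{x,y}:\bU_x\to\bU_y$, for $y\in W(x)$, be equivariant isomorphisms which tend uniformly to the identity as $y\to x$. Let $\sigma$ be a continuous invariant section over an open invariant set. If the forward $a$-orbit of $x$ has a limit point in this set, then $I_{x,y}\sigma(x)=\sigma(y)$. Moreover, $I$ preserves the flag of $\bU$ and the metrics on its quotients.
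\end{lemma}

\begin{proof}
The iterates of $I_{x,y}\sigma(x)-\sigma(y)$ accumulate at $0$, so it vanishes by \eqref{eq:distal}. Apply this to the tensor squares of the unit Pl\"ucker vectors of the flag, and then to the metrics.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $F$ be a continuous invariant line subbundle of a smooth tame bundle, defined over a nonempty open invariant set. Then there is a continuous, nowhere zero section $\sigma$ over all of $X$, defined up to sign, which spans $F$ where $F$ is defined. It lies in a single weight bundle, of weight $\lambda$ say, and $a\cdot\sigma(x)=\pm e^{\lambda(a)}\sigma(a\cdot x)$.
\end{lemma}

\begin{proof}
At a periodic point $F$ is an eigenline, so it lies in a weight bundle. By density of periodic points and transitivity, it lies in the same weight bundle everywhere. Twist so that its weight is $0$. Take the smallest member of the flag which contains $F$. Over a nonempty open invariant set, $F$ has nonzero image in the top quotient of that member. Let $\pm\sigma\in F$ have image of length one.

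By Lemma~\ref{lem:hol}, $\sigma\otimes\sigma$ is invariant under holonomies between generic points. These points are dense and closed under the local product. So $\sigma\otimes\sigma$ is uniformly continuous on them and extends to $X$. The extension is invariant under $A$ and both holonomies, so it has no zeros.
\end{proof}

\begin{proposition}\label{prop:tame}
The bundle $TX$ is tame, and its weights are the periodic exponents. In particular, the action is totally Anosov.
\end{proposition}

\begin{proof}
\emph{Step 1: a dominated splitting.} List the exponents with multiplicity as $\lambda_1,\dots,\lambda_d$. Choose a transitive Anosov element $a$ at which distinct exponents take distinct values, and order them so that $\lambda_i(a)$ decreases. Fix $r$ and put $\chi=\lambda_1+\dots+\lambda_r$. We claim that, uniformly in $x$,
\begin{equation}\label{eq:sing}
\|\Lambda^rD(na)_x\|=e^{n\chi(a)+o(n)}.
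\end{equation}

Fix a small $\delta>0$. Shadowing pseudo-orbits in a fine finite net gives a subshift of finite type, with shift $\theta$, and H\"older maps $\omega\mapsto x(\omega)\in X$ and $\omega\mapsto b(\omega)\in B(a,\delta)$ with $b(\omega)\cdot x(\omega)=x(\theta\omega)$. Every point of $X$ is a bounded translate of some $x(\omega)$. The cocycle $e^{-\chi(b(\omega))}\Lambda^rDb(\omega)$ has spectral radius one on periodic orbits. By \cite[Theorem 1.3]{Ka11}, a H\"older cocycle with this property grows uniformly subexponentially. Hence $\|\Lambda^rD(na)\|=O(e^{n\chi(a)+C\delta n})$. As $\delta$ is arbitrary, this is the upper bound in \eqref{eq:sing}.

For the lower bound we argue as in \cite{DG}. Close up the orbit segment from $(-na)\cdot x$ to $(2na)\cdot x$. This gives a point $q$, fixed by some $b=3na+O(1)$, whose first $n$ iterates are within $O(e^{-cn})$ of those of $x$. We have $\|\Lambda^rDb_q\|\ge e^{\chi(b)}$. The upper bound, applied to the rest of the period, gives $\|\Lambda^rD(na)_q\|\ge e^{n\chi(a)-o(n)}$. By telescoping and the upper bound, the products at $q$ and $x$ differ by at most $e^{n\chi(a)-cn+o(n)}$. This proves \eqref{eq:sing}.

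Uniform exponential gaps between singular values give a dominated splitting \cite{BG}. So $TX=\bigoplus E_\lambda$, with H\"older $A$-invariant summands, and the cocycle $C(b,x)=e^{-\lambda(b)}Db|_{E_\lambda(x)}$ is subexponential along $\R a$. It therefore has equivariant holonomies $I^s$ and $I^u$.

\emph{Step 2: the flag.} Fix a periodic point $p$ and an element $g$ of its stabilizer in the Weyl chamber of $a$. The powers of $D=C(g,p)$ grow polynomially. If $y\in W^u(p)$ and $t\cdot y\in W^s(p)$ with $t\in A$, call
\[
J=I^s_{t\cdot y,p}\,C(t,y)\,I^u_{p,y}\in GL(E_\lambda(p))
\]
a \emph{loop}. Given loops $J_1,\dots,J_m$, follow the orbit from $(-ng)\cdot y_i$ to $(t_i+ng)\cdot y_i$ for each $i$ in turn. This closed pseudo-orbit has exponentially small jumps, so it is shadowed exponentially well by a periodic orbit. Comparing the two by holonomies shows that the return map of $C$ along this orbit is conjugate to
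\[
D^{2n}J_m\cdots D^{2n}J_1+O(e^{-cn}).
\]
Its eigenvalues have modulus one. So $|\det J_i|=1$, and the trace of $D^{2n}J_m\cdots D^{2n}J_1$ has modulus at most $d+o(1)$. This trace is a polynomial in $n$ with almost periodic coefficients. Being bounded, it is almost periodic, and returns arbitrarily close to its value at $n=0$. Thus $|\operatorname{tr}(J_m\cdots J_1)|\le d$.

Choose a composition series of $E_\lambda(p)$ for the semigroup generated by the loops. On the sum of the quotients this semigroup spans a semisimple algebra, whose trace form is nondegenerate. So the semigroup is bounded there, and its closure is a compact group. Choose invariant metrics on the quotients.

Transport this flag and these metrics to the homoclinic points of $A\cdot p$ by $C$ and $I^u$. By invariance under loops, the result is well defined and agrees with transport by $C$ and $I^s$. Homoclinic points are dense and closed under the local product. So the structure extends continuously and invariantly to $X$.
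\end{proof}

Let $\Delta$ contain one representative $\alpha$ of each ray of nonzero weights. The bundle $E^\alpha=\bigoplus_{\kappa>0}E_{\kappa\alpha}$ is tangent to the coarse Lyapunov foliation $W^\alpha$. The coarse bundles inside a stable bundle can be ordered so that every partial sum is tangent to a common stable foliation (the circular ordering of \cite{SV}). So any two points of a stable leaf are joined by a path of coarse legs. By repeated use of Journ\'e's theorem, an object which is uniformly smooth along $\mc O$ and every $W^\alpha$ is smooth.

\section{Normal forms}

The results of this section are versions of the normal form theory of \cite{GK,Ka20}, and of \cite{BEFRH} for bundles. Let $a$ contract a stable or coarse Lyapunov foliation $W$. Let $\bV$ be a smooth tame bundle and $\Lambda\in\R$. Let $\mc P^\Lambda_x(\bV)$ consist of the smooth sections $s$ over $W(x)$ such that, for all $m$ and $\ve>0$, the $C^m$ norm of $(na)_*s$ on the unit ball about $(na)\cdot x$ is $O(e^{(\Lambda+\ve)n})$. We call these sections \emph{polynomial}.

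\begin{lemma}\label{lem:poly}
The spaces $\mc P^\Lambda_x(\bV)$ depend only on the leaf, vary continuously in the $C^\infty_{\loc}$ topology, and form a tame bundle. For large $\Lambda$ their values span $\bV_x$.
\end{lemma}

\begin{proof}
The bundle $J^r$ of $r$-jets of sections along $W$ is tame. The weights of the kernel of $J^{r+1}\to J^r$ satisfy $\lambda(a)\ge cr-C$. So the sum $J^{\le\Lambda}$ of the weight bundles with $\lambda(a)\le\Lambda$ is independent of $r$ for large $r$. The jet of a section in $\mc P^\Lambda_x$ lies in $J^{\le\Lambda}$. We show that this map is an isomorphism.

Given a jet in $J_x^{\le\Lambda}$, let $s_n$ be the Taylor polynomial of order $r$ of its image at $(na)\cdot x$. Then $s_{n+1}-a_*s_n$ has zero $r$-jet and $C^{r+1}$ norm $O(e^{(\Lambda+\ve)n})$. A compact subset of $W(x)$ is carried into a ball of radius $O(e^{-cn})$. On that ball, the difference has $C^m$ norm $O(e^{(\Lambda+\ve-c(r+1-m))n})$. Pulling back costs at most $e^{C(m+1)n}$. So for large $r$ the sections $(-na)_*s_n$ converge in $C^m_{\loc}$, uniformly in $x$.

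The same estimate shows that the limit is independent of all choices, and that a polynomial section with zero jet vanishes. The limit is continuous and equivariant in the jet. Hence it satisfies the required bound on balls of every fixed radius, which also shows that the space depends only on the leaf.
\end{proof}

Now take $W=W^\alpha$. Let $V=V_1\oplus\dots\oplus V_m$ be a sum of Euclidean spaces modelling the quotients of the flags of the $E_{\kappa\alpha}$. Order them so that their weights $\kappa_j\alpha$ satisfy $\kappa_1\ge\dots\ge\kappa_m$, and in the order of the flag within each weight. Give $V_j$ degree $\kappa_j$. Let $T$ be the group of maps
\[
(gv)_j=O_jv_j+P_j(v_{j+1},\dots,v_m),\qquad O_j\in O(V_j),
\]
where $P_j$ is a polynomial of weighted degree at most $\kappa_j$, with constant terms allowed. It is the semidirect product of a compact group and a unipotent group.

Choose polynomial functions on $W^\alpha(x)$, each in a single weight bundle, whose differentials at $x$ are dual to an adapted orthonormal frame. They vanish at $x$. Counting dimensions shows that their monomials span the polynomial functions. They are coordinates on a ball of uniform size, and hence, by equivariance, they give a diffeomorphism $W^\alpha(x)\to V$. Call its inverse a \emph{homogeneous chart}.

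Two such charts on the same leaf differ by a polynomial map which does not raise weighted degrees. By Lemma~\ref{lem:hol}, its linear part on each weight space preserves the flag and the metrics, so the map lies in $T$. A \emph{chart at $x$} will mean a map $\psi:V\to W^\alpha(x)$, with $\psi(0)=x$, which differs from a homogeneous chart by an element of $T$. An element $b\in A$ takes charts to charts, up to the dilation by $e^{\kappa_j\alpha(b)}$ on $V_j$. In particular, $\ker\alpha$ permutes the charts.

The translates of $V_{\le j}=V_1\oplus\dots\oplus V_j$ define invariant foliations $W_0\subset W_1\subset\dots\subset W_m=W^\alpha$, where $W_0$ is the foliation by points. The leaves of $W_j$ have charts with the analogous group $T_j$. We call a self-map of such a leaf a \emph{$T_j$-map} if it lies in $T_j$ in charts. The quotient $V_j(x)=W_j(x)/W_{j-1}$ is a Euclidean space, whose origin is the class of $x$.

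\section{The factor attached to a wall}

Fix a wall $H=\ker\alpha$. Let $\pi=\pi_H:X\to Y=Y_H$ identify the points which no continuous $H$-invariant function separates. Then $Y$ is compact and metrizable, and $A/H\cong\R$ acts on it. If $\beta$ is not proportional to $\alpha$, then an element of $H$ contracts $W^\beta$, so $\pi$ is constant on its leaves.

Let $\mc U\subset Y$ be open. Multiplying by a cutoff function from $Y$ shows that a continuous $H$-invariant function on $\pi^{-1}\mc U$ is constant on the fibers of $\pi$. Call a bundle over $\pi^{-1}\mc U$ with an $H$-action \emph{distal} if it has a continuous $H$-invariant flag, and $H$ acts isometrically on the quotients.

\begin{lemma}\label{lem:rank}
Let $\mc U\neq\emptyset$, and let $Q$ be a continuous $H$-invariant positive semidefinite form on a distal bundle $\bU$ over $\pi^{-1}\mc U$. Over some nonempty open subset of $\mc U$, the kernel of $Q$ is a continuous distal subbundle.
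\end{lemma}

\begin{proof}
Let $\bU_1$ be the first member of the flag. The eigenvalues of $Q|_{\bU_1}$ are continuous and $H$-invariant, so they are functions on $\mc U$. Shrink $\mc U$ so that the rank of $Q|_{\bU_1}$ is constant. Then $Q'(u)=\min_{u_1\in\bU_1}Q(u+u_1)$ is a continuous invariant form on $\bU/\bU_1$. The kernel of $Q$ is an extension of $\ker Q'$ by $\ker Q|_{\bU_1}$. Conclude by induction on the length of the flag.
\end{proof}

\part{Examples}

\section{Actions with Jordan blocks}

Both alternatives of Theorem~\ref{thm:main} occur with unbounded derivatives along a wall.

Let $\rho$ be an Anosov action of $\Z^k$ by automorphisms of $\mathbb T^d$ without rank one factors, and let $\nu:\Z^k\to\Z$ be a nonzero homomorphism. Then
\[
b\cdot(x,y)=\big(\rho(b)x,\ \rho(b)(y+\nu(b)x)\big)
\]
is an algebraic action without rank one factors. Its Oseledets bundles have no invariant conformal structure.

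Next, let $B\in SL(2,\Z)$ be hyperbolic and let $\varphi:\mathbb T^2\to\R^2$ be smooth. The maps
\[
f(x,y,z)=(Bx,\ By,\ B^2z+\varphi(x)),\qquad g(x,y,z)=(x,\ y+x,\ z)
\]
generate an Anosov action on $\mathbb T^6$ with constant exponents. For suitable $\varphi$ the Lyapunov splitting is not smooth \cite{dlL}, so the action is not algebraic. The wall is generated by $g$, whose derivatives grow linearly. The factor is $(x,y,z)\mapsto(x,z)$. Its fibers are not always orbit closures of the wall, since $g$ has a dense set of finite orbits.

\part{Rank One Factors}

Throughout this part, $H=\ker\alpha$ is a wall and $\pi=\pi_H$.

\section{Level sets in a coarse Lyapunov leaf}

\begin{proposition}\label{prop:level}
For $0\le j\le m$ there is a nonempty open invariant set $Y_j\subset Y$ with the following properties.
\begin{enumerate}
\item[(a)] For each compact subset of $Y_j$ there are a compact set $\mc B$ of charts of $W_j$ and a neighborhood $\Omega$ of $0\in V_{\le j}$ as follows. Any two points in one fiber of $\pi$ over that subset have charts $\psi,\psi'\in\mc B$ with $\pi\psi=\pi\psi'$ on $\Omega$.
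\item[(b)] There is a subspace $K\subset V_{\le j}$, and near each point of $\pi^{-1}Y_j$ a continuous family of charts $\psi$, called \emph{straight}, as follows. The translates of $K$ are the orbits of the identity component of the group of $T_j$-maps preserving $\pi$. The origin is isolated in its fiber under the map $V_{\le j}/K\to Y$ induced by $\pi\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The case $j=0$ is trivial. Assume the result for $j-1$, with subspace $K$. Let $\mc U$ be a nonempty open set with compact closure in $Y_{j-1}$. We will shrink it finitely many times, and finally put $Y_j=A\cdot\mc U$. Below, \emph{bounded} means uniformly bounded over $\mc U$. Fix a compact set $\mc B_0$ of charts of $W_j$ which contains a chart at every point and is invariant under $\prod O(V_i)$.

\emph{Step 1: confinement.} For $x\in\pi^{-1}\mc U$ and small $v\in V_j(x)$, let $\ell_v$ be the corresponding leaf of $W_{j-1}$. Straight charts at points near $x$ give maps $q_v:\ell_v\to V_{\le j-1}/K$, continuous in $v$. On all of $\ell_v$, the map $\pi$ factors through $q_v$.

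By (b), $\pi$ stays away from $\pi(x)$ on a set $\{|q_0|=r\}$. The same is then true on $\{|q_v|=r\}$ for small $v$ and nearby $x$. By compactness there are $\eta,\rho>0$ with this property: if a connected subset of the slab $\bigcup_{|v|\le\rho}\ell_v$ contains $x$, and its image under $\pi$ has diameter at most $\eta$, then $q_v$ is bounded on it. Put $\Omega=\{|v_{\le j-1}|\le\rho,\ |v_j|\le\rho\}$. Decrease $\rho$ so that $\operatorname{diam}\pi\psi(\Omega)\le\eta/2$ for $\psi\in\mc B_0$.

\emph{Step 2: symmetries of the slab.} Let $N_v$ be the unipotent radical of the group of $T_{j-1}$-maps of $\ell_v$, with lower central series $N_v=N_v^1\supset N_v^2\supset\cdots$. Let $S_v=\{g\in N_v:q_vg=q_v\}$. In straight charts these are fixed groups. The vector group
\[
Z_v^i=S_vN^i_v/S_vN_v^{i+1}
\]
is a quotient of $N^i_v/N_v^{i+1}$, on which $T_{j-1}$ acts through a compact group. So it has a Euclidean norm which is independent of the chart and preserved by $H$.

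Let $G(x)$ be the group of unipotent $T_j$-maps of $W_j(x)$ which fix $x$. Its elements preserve each $\ell_v$. Define connected unipotent groups
\[
G^i(x)=\{g\in G(x):\ g|_{\ell_v}\in S_vN_v^i\text{ for all }|v|\le\rho\}.
\]
They decrease from $G(x)$ to a group $G^\infty(x)$ which preserves $\pi$ on the slab. Restriction gives a homomorphism $\theta_i$ from $G^i(x)$ to the sections of $Z^i$ over $\{|v|\le\rho\}$, with kernel $G^{i+1}(x)$.

The Lie algebras of the $G(x)$ form a distal bundle. Apply Lemma~\ref{lem:rank} successively to the $H$-invariant forms $\xi\mapsto\int|d\theta_i(\xi)(v)|^2dv$. After shrinking $\mc U$, all the $G^i(x)$ vary continuously. After shrinking once more, every bounded element of the image of $\theta_i$ has a bounded preimage.

\emph{Step 3: properness.} We claim that if $\psi$ is any chart at $x$ with $\operatorname{diam}\pi\psi(\Omega)\le\eta$, then $\pi\psi=\pi\psi'$ on $\Omega$ for some bounded chart $\psi'$ at $x$.

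Write $\psi=g\psi_0$ with $\psi_0\in\mc B_0$ and $g\in G(x)$. By Step 1, for $|v|\le\rho$ the polynomial $q_vg$ is bounded on a ball of definite size in $\ell_v$. So its coefficients are bounded. Orbits of unipotent linear groups are closed, so $g\mapsto q_vg$ is a proper map on $S_v\backslash N_v$. Hence $g|_{\ell_v}$ is an element of $S_v$ times a bounded element.

If $g\in G^i(x)$ has this property, then $\theta_i(g)$ is bounded. Choose a bounded $g_i\in G^i(x)$ with the same image. Then $gg_i^{-1}$ lies in $G^{i+1}(x)$ and has the same property. After finitely many steps, $g=g_\infty g'$ with $g_\infty\in G^\infty(x)$ and $g'$ bounded. Take $\psi'=g'\psi_0$.

\emph{Step 4: proof of} (a). Let $\psi_1\in\mc B_0$ be a chart at $x_1\in\pi^{-1}\mc U$. Define
\[
D(x)=\min\Big\{\eta/4,\ \inf_{\psi}\ \sup_{\Omega}\ d(\pi\psi,\pi\psi_1)\Big\},
\]
where $\psi$ runs over all charts at $x$. This function is $H$-invariant and upper semicontinuous. By Step 3, the infimum may be taken over a compact set of charts, so $D$ is also lower semicontinuous on $\pi^{-1}\mc U$. It is therefore constant on fibers. Since $D(x_1)=0$, this proves (a) over $\mc U$. It follows over $A\cdot\mc U$ by equivariance.

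\emph{Step 5: local symmetries are global.} Let $\mf t(x)$ be the Lie algebra of the group of $T_j$-maps of $W_j(x)$. Let $\mf s_r(x)\subset\mf t(x)$ consist of the fields along whose trajectories $\pi$ is constant in the open leafwise ball of radius $r$. This is a linear subspace, since the condition says that certain distributional derivatives vanish. Its dimension is upper semicontinuous in $x$. Since $A$ expands and contracts balls, the minimum $d$ of this dimension over $X$ does not depend on $r$. At a generic point the dimension equals $d$ for every $r$. By (a), the same holds on the whole fiber of a generic point over $\mc U$.

Fix $r$ much smaller than the sets $\psi(\Omega)$ in (a). Shrink $\mc U$ around the image of such a fiber so that $\dim\mf s_r=d$ over $\mc U$. Then $\mf s_r=\mf s_R$ for all $R\ge r$. So $\mf s_r$ is the Lie algebra $\mf s$ of the group of $T_j$-maps which preserve $\pi$ on the entire leaf, and $\mf s$ is a continuous invariant bundle over $\pi^{-1}(A\cdot\mc U)$.

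The maps $\psi'\psi^{-1}$ in (a) preserve $\mf s$. Hence the dimensions of the space $\mf s\cdot x\subset T_xW_j$, and of its intersections with the $T_xW_i$, are functions on $\mc U$. Shrink $\mc U$ so that they are constant.

\emph{Step 6: proof of} (b). The bundle $\mf s$ is the sum of its intersections with the weight bundles of $\mf t$, because this is true at periodic points. Choose, locally continuously, fields $\xi_1,\dots,\xi_l\in\mf s$ of pure weight whose values at $x$ are a basis of $\mf s\cdot x$ and part of an adapted orthonormal frame. Let $\psi_0(t,q)$ be the homogeneous chart of this frame, where $t\in\R^l$ corresponds to the $\xi_i(x)$. Put
\[
\psi(t,q)=\exp(t_1\xi_1)\cdots\exp(t_l\xi_l)\,\psi_0(0,q).
\]
The map $\psi_0^{-1}\psi$ commutes with dilations and has identity derivative at $0$. So it lies in $T_j$, and $\psi$ is a chart. Each plane $q=\text{const}$ lies in an orbit of $\mf s$. Near $x$ the orbits have dimension $l$, so the fields of $\mf s$ are tangent to these planes near $x$. Being polynomial, they are tangent everywhere. The plane $q=0$ is the new subspace $K$.

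Finally, let $y_n\to x$ in $W_j(x)$ with $\pi(y_n)=\pi(x)$. By (a) there are bounded $T_j$-maps $g_n$, with $g_n(x)=y_n$, which preserve $\pi$ near $x$. Pass to a subsequence with limit $g$. Then $g_ng^{-1}$ tends to the identity, takes $x$ to $y_n$, and preserves $\pi$ on the ball of radius $2r$.

Write $g_ng^{-1}=\exp(s_n)\exp(\zeta_n)$, with $s_n\in\mf s$ and $\zeta_n$ in a fixed complement of $\mf s$. If infinitely many $\zeta_n$ were nonzero, then iterating $\exp(\zeta_n)$ would show that a limit of $\zeta_n/|\zeta_n|$ lies in $\mf s_r=\mf s$. So $y_n$ lies on the orbit of $x$ for large $n$.
\end{proof}

\section{Constructing the factor}\label{sec:factor}

We now prove Theorem~\ref{thm:factor}. We may assume that $\pi$ is not constant on some leaf of $W^\alpha$. Then $Y$ contains two distinct asymptotic points, so the flow on $Y$ is not periodic. In other words,
\begin{equation}\label{eq:faithful}
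\text{only the elements of $H$ act trivially on $Y$.}
\end{equation}

Apply Proposition~\ref{prop:level} with $j=m$ to $W^\alpha$, and also to the opposite coarse foliation if there is one. Let $X^\circ$ be the preimage of the intersection of the resulting open sets. It is open, dense and invariant.

Choose a transitive Anosov element $a$, with $\alpha(a)>0$, very close to an element of $H$ lying on no other wall. Then $W^\alpha$ is the slow part of $W^u=W^u_a$. The complementary fast foliation is uniformly smooth inside $W^u$, and $\pi$ is constant on its leaves. Project along it to $W^\alpha(x)$ and use a straight chart. For $x\in X^\circ$ this gives a submersion
\[
q^u_x:W^u(x)\to Q^u=V/K
\]
through which $\pi$ factors. The induced map on $Q^u$ has discrete fibers near $0$. Let $K^u$ be the foliation by the fibers of $q_x^u$. Define $q^s_x$, $Q^s$ and $K^s$ in the same way.

\begin{lemma}\label{lem:rect}
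Let $x\in X^\circ$, and let $y\in W^u(x)$ and $x'\in W^s(x)$ be close to $x$. Let $y'\in W^u(x')$ be the image of $y$ under weak stable holonomy.
\begin{enumerate}
\item If $y\in K^u(x)$, then $y'\in K^u(x')$.
\item If $x'\in K^s(x)$, then $y'\in H\cdot K^s(y)$. The induced map $q_x^u(y)\mapsto q^u_{x'}(y')$ is a polynomial automorphism of bounded degree.
\end{enumerate}
The same holds with $s$ and $u$ exchanged.
\end{lemma}

\begin{proof}
(1) By continuity we may take $x$ generic. Let $\gamma$ be a short path in $K^u(x)$ from $x$ to $y$, with holonomy image $\gamma'$. Each point of $\gamma'$ is forward asymptotic to a small translate of a point of $\gamma$, and $\pi$ is constant on $(na)\cdot\gamma$. So $\pi((na)\cdot\gamma')$ has small diameter for all large $n$.

Take $n$ such that $(na)\cdot x'$ is near a fixed point of $X^\circ$. As in Step 1 above, $q^u$ is then uniformly bounded on the connected set $(na)\cdot\gamma'$. Since $-a$ contracts the quotients $W^u/K^u$, the map $q^u_{x'}$ is constant on $\gamma'$.

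(2) By the stable version of (1), $y'\in t\cdot K^s(y)$ for a small $t\in A$. So $\pi(y')=t\cdot\pi(y)$. As $\pi(x')=\pi(x)$, Proposition~\ref{prop:level}(a) gives $z\in W^u(x)$ with $\pi(z)=\pi(y')$. The points $z$ and $y$ are backward asymptotic. If $x$ is generic, it follows that $t$ fixes every point of $Y$, so $t\in H$ by \eqref{eq:faithful}. By continuity, $t\in H$ for all $x$. Thus the holonomy preserves $\pi$.

Let $x_\tau$ be a path in $K^s(x)$ starting at $x$, and let $y_\tau$ be the holonomy images of $y$. As in Step 6, for small $\tau$ there are maps $P_\tau:W^\alpha(x)\to W^\alpha(x_\tau)$ which preserve $\pi$ on a ball of fixed size, lie in $T$ in straight charts, and tend to the identity. They take level sets to level sets, so they induce polynomial maps $\bar P_\tau$ of $Q^u$.

A polynomial of bounded degree is determined by its values on a suitable finite set, and the fibers of $\pi$ in $Q^u$ are discrete. So $\bar P_\tau$ is unique near the identity, and hence continuous in $\tau$. The path $\tau\mapsto\bar P_\tau^{-1}q^u_{x_\tau}(y_\tau)$ lies in a discrete fiber, so it is constant. Thus the holonomy equals $\bar P_\tau$ for small $\tau$. For general $x'$, subdivide the path and use that $T$ is a group.
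\end{proof}

\begin{lemma}
The distribution $\mc K=TK^u\oplus TK^s\oplus TH$ on $X^\circ$ extends to the tangent bundle of a smooth invariant foliation $\mc F$ of $X$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of the local leaves $H\cdot K^s(y)$ over $y\in W^u_{\loc}(x)$. By Lemma~\ref{lem:rect}(2), $\Sigma$ is also foliated by unstable leaves. It is smooth by Lemma~\ref{lem:J}. Extend $q_x^u$ to a map $q:\Sigma\to Q^u$ which is constant along $H\cdot K^s$. It is uniformly smooth along $W^u$ by Lemma~\ref{lem:rect}(2), so it is a smooth submersion by Journ\'e's theorem. Its kernel is $\mc K$.

Hence $\mc K$ has integral manifolds and is uniformly smooth along $W^u$, locally in $X^\circ$. By symmetry it is so along $W^s$, and by invariance along $\mc O$. So $\mc K$ is smooth and integrable on $X^\circ$.

By Lemma~\ref{lem:ext}, the top exterior power of $\mc K$ extends to $X$. It is spanned by a continuous section $\pm\sigma$, which $A$ multiplies by a character $e^{\chi}$. Let $p\in X^\circ$ be periodic. Near its orbit, $\log\|\sigma\|$ solves a cohomological equation with smooth data. The usual series shows that it is smooth along $W^s(p)$.

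Twist the bundle so that $\sigma\otimes\sigma$ is invariant. As $A\cdot p$ is compact, this section then lies in $\mc P^0_p$. By Lemma~\ref{lem:poly} and density of periodic points, it is polynomial, and so uniformly smooth, along all stable leaves. The same holds for unstable leaves. So the extension of $\mc K$ is smooth on $X$, and it is integrable by density.
\end{proof}

\begin{lemma}
Some leaf of $\mc F$ is compact with finite holonomy.
\end{lemma}

\begin{proof}
Choose a periodic point $p\in X^\circ$ such that $\pi(p)$ is not fixed by the flow. The set $Z=\pi^{-1}(A\cdot\pi(p))$ is compact and lies in $X^\circ$. By Proposition~\ref{prop:level} and compactness, there are $\ve,\eta>0$ as follows: if $x\in Z$ and a leaf of $K^u$ lies at distance exactly $\ve$ from $x$ in $W^u(x)$, then its image is at distance at least $\eta$ from $\pi(x)$.

Let $x,z$ be very close points of $\pi^{-1}\pi(p)$. Write $z=t\cdot z'$, with $z'\in W^s_{\loc}(w)$ and $w\in W^u_{\loc}(x)$. For all real $\tau\ge0$, the point $\pi(\tau a\cdot w)$ is within $\eta/2$ of $\pi(\tau a\cdot z)=\pi(\tau a\cdot x)$. So the distance from $\tau a\cdot x$ to $K^u(\tau a\cdot w)$ never reaches $\ve$, and $w\in K^u(x)$. Reversing time gives $z'\in K^s(w)$. Then $t$ fixes $\pi(p)$, so $t\in H$. Hence $z$ is in the local leaf of $\mc F$ through $x$.

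The leaf $F=\mc F(p)$ is therefore open and closed in its fiber, so it is compact. It has a tubular neighborhood whose closure meets the fiber only in $F$. As $\pi$ is constant on leaves, all leaves passing near $p$ stay in this neighborhood. So the holonomy maps of $F$ are all defined on one small transversal.

By Lemma~\ref{lem:rect}, they act on $Q^u$ by polynomials of bounded degree which preserve $\pi$. The fibers of $\pi$ in a small ball are finite, so there are only finitely many such polynomials. The same holds on $Q^s$.

Suppose that a holonomy map is trivial on both. On the transversal it commutes with the local flow and respects the stable and unstable foliations. So it fixes the weak stable and weak unstable leaves of $p$ pointwise. It then preserves every stable leaf and every unstable leaf, so it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
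By Reeb stability, the compact leaves with trivial holonomy fill a nonempty open invariant set. Measure their volume $v$ using the density defined by $\sigma$. Then $v$ is continuous on this set, and $v(b\cdot x)=e^{\chi(b)}v(x)$. Evaluating at a periodic point gives $\chi=0$. By transitivity, $v$ is constant.

The volume of leaves is lower semicontinuous and this set is dense. So all leaves of $\mc F$ have uniformly bounded volume, and in particular they are compact. By Epstein's theorem \cite{Ep}, such a foliation has finite holonomy groups. Hence $X/\mc F$ is a closed orbifold and $X\to X/\mc F$ is a smooth submersion. The group $A/H$ acts on it by a smooth flow. This flow is Anosov, with bundles induced by $E^u/TK^u$ and $E^s/TK^s$. The first is nonzero, since otherwise $\pi$ would be constant along $W^\alpha$.
\end{proof}

\part{A Homogeneous Structure}

In this part we assume the hypothesis of Theorem~\ref{thm:hom}. It passes to connected finite covers. Indeed, if $\varphi$ is continuous and $H$-invariant on a cover, then the symmetric functions of its values on the fibers are constant along coarse leaves. So $\varphi$ takes finitely many values on each leaf, and is constant there.

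Each $\pi_H$ is constant on stable and unstable leaves. By local product structure and connectedness, $Y_H$ is a single orbit, that is, a point or a circle.

\section{Regularity of invariant tensors}

Fix $\alpha\in\Delta$ and $H=\ker\alpha$. An \emph{admissible family} is a tame bundle $\bU$ with continuous equivariant linear maps $s\mapsto u_s$, from $\bU_x$ to $C^0(W^\alpha(x))$, whose image depends only on the leaf.

\begin{lemma}\label{lem:adm}
An admissible family consists of polynomials of bounded degree.
\end{lemma}

\begin{proof}
We use downward induction on $j$, for families whose members are constant along $W_{j-1}$. The case $j=m+1$ is trivial, and the case $j=1$ is the lemma.

We first show that the members are polynomial in $v_j$. Let $\mc E_x$ be the space of functions that they induce on $V_j(x)$. By equivariance under a contraction, these functions have uniformly polynomial growth. So
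\[
Q(s)=\int_{V_j(x)}u_s(v)^2e^{-|v|^2}dv
\]
is a continuous $H$-invariant form on $\bU$. It vanishes on each weight bundle whose weight is nonzero on $H$, and the sum of the other weight bundles is distal. Its rank is $\dim\mc E_x$, which is $A$-invariant. By Lemma~\ref{lem:rank}, and since $Y_H$ is one orbit, the rank is constant.

Thus $x\mapsto\mc E_x$ is a continuous $H$-invariant map into a Grassmannian of $L^2(V_j,e^{-|v|^2}dv)$ modulo $O(V_j)$. This target is a metric space, so the map factors through $Y_H$. It is therefore constant along $W_j(x)$ and invariant under some $b$ with $\alpha(b)<0$. Consequently, the closed group of similarities of $V_j(x)$ which preserve $\mc E_x$ is transitive, and contains a contraction fixing the origin.

The adjoint action of that contraction separates the translation parts of the Lie algebra from the linear parts. So the group contains all translations. A finite dimensional translation invariant space of continuous functions consists of exponential polynomials. Here the finite set of frequencies is invariant under a contraction, so it is $\{0\}$. Hence the members of the family are polynomial in $v_j$, of degree at most some $D$.

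Now use induction on $D$. If $D=0$, the members are constant along $W_j$ and we are done. Otherwise, note that constant vector fields in the direction $V_j$ are well defined on $W^\alpha(x)/W_{j-1}$. The derivatives of the $u_s$ along these fields form an admissible family of smaller degree in $v_j$. So they are polynomials of bounded degree.

Integrating, we find for each $s$ a polynomial $p$ of bounded weighted degree such that $u_s-p$ is constant along $W_j$. The pairs $(s,p)$ with this property form an extension of $\bU$ by a tame bundle of polynomials. So the functions $u_s-p$ form an admissible family, and the case $j+1$ applies.
\end{proof}

\begin{proposition}\label{prop:smooth}
Every continuous invariant section $\tau$ of a smooth tame bundle $\bV$ is smooth.
\end{proposition}

\begin{proof}
For each $\alpha$, the functions $\langle s,\tau\rangle$ with $s\in\mc P^\Lambda(\bV^*)$ form an admissible family. For large $\Lambda$, Lemmas~\ref{lem:poly} and~\ref{lem:adm} show that $\tau$ is uniformly smooth along $W^\alpha$. It is so along $\mc O$ by invariance. Apply Journ\'e's theorem.
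\end{proof}

Apply this to the projections onto the weight bundles, to the twisted squares of the Pl\"ucker vectors of the flags, and to the metrics. It follows that all these structures are smooth.

\section{A homogeneous bundle of frames}

From now on, let $V$ model the sum of all the $E_\lambda$ with $\lambda\ne0$. Let $\delta_b$ act by $e^{\lambda(b)}$ on the part of weight $\lambda$. The frames which are adapted to the flags, and orthonormal on the quotients, form a smooth principal bundle. The group $A$ acts on it by bundle automorphisms, $b\cdot e=Db\circ e\circ\delta_b^{-1}$.

Consider all smooth $A$-invariant reductions of this bundle to algebraic subgroups, over all connected finite covers of $X$. Choose one, $P$, whose group $L$ has least dimension. Replace $X$ by a finite cover so that $P$ is defined over $X$ and $L$ is connected. Then $L=C\ltimes U$, with $C$ compact and $U$ unipotent.

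\begin{lemma}\label{lem:const}
Every smooth, $A$-invariant, $L$-equivariant map from $P$ to an algebraic representation of $L$ is constant.
\end{lemma}

\begin{proof}
Choose a flag in the representation on whose quotients $L$ acts through $C$. Suppose that the map is constant modulo one member of the flag. Modulo the next smaller member, it takes values in an affine space on which $L$ acts by isometries with closed orbits. The induced map from $X$ to the orbit space is continuous and invariant, hence constant. So the preimage of a value is a smooth invariant reduction of $P$ to its stabilizer. By minimality that stabilizer is $L$, and the map is constant modulo the smaller member too.
\end{proof}

The smooth bundle $TP/L$ is an extension of $TX$ by a pure bundle of weight $0$. It is tame, so its weight splitting is smooth by Proposition~\ref{prop:smooth}. This lifts each $E_\lambda$, $\lambda\neq0$, invariantly to $P$. Using the frames and the actions of $A$ and $L$, we obtain a parallelism $Z\mapsto Z^*$ of $P$ by the vector space
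\[
\mf g=\mf a\oplus\mf l\oplus V,\qquad b_*Z^*=(\delta_bZ)^*,
\]
where $\delta_b$ is trivial on $\mf a\oplus\mf l$.

\begin{proposition}\label{prop:G}
The fields $Z^*$ are complete and form a Lie algebra. So $P=\Gamma\backslash G$, with $G$ simply connected and $\Gamma$ discrete. The Zariski closure of $\Ad\Gamma$ contains $\Ad G$.
\end{proposition}

\begin{proof}
The structure function of the parallelism defines an invariant section of a tame bundle over $X$. Being bounded, this section has weight $0$. So the function is $A$-invariant, and it is constant by Lemma~\ref{lem:const}.

The fields in $\mf a$ and $\mf l$ are complete. Let $Z$ have weight $\lambda$, and let $\lambda(b)<0$. For $e\in P$, write $(nb)\cdot e=e_nl_n$, with $e_n$ in a compact set and $l_n\in L$ of polynomial growth. The trajectory of $Z^*$ through $e$ is carried to the trajectory of $(e^{n\lambda(b)}l_nZ)^*$ through $e_n$. Since $e^{n\lambda(b)}l_nZ\to0$, it exists for all time. So $\mf g$ is spanned by complete fields. By Palais' theorem it integrates to a right action of $G$, which is transitive and locally free.

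By Chevalley's theorem, it remains to show that a $\Gamma$-invariant line $F$ in a tensor representation of $GL(\mf g)$ is $G$-invariant. The map $\Gamma g\mapsto g^{-1}F$ defines an invariant line subbundle of the associated tame bundle over $X$. Let $\sigma$ be given by Lemma~\ref{lem:ext}. By Proposition~\ref{prop:smooth}, $\sigma\otimes\sigma$ is smooth. It defines an $A$-invariant equivariant function on $P$, which is constant by Lemma~\ref{lem:const}. So $g^{-1}F$ is independent of $g$.
\end{proof}

\section{Removing the unipotent isotropy}\label{sec:lie}

We have $X=\Gamma\backslash G/L$, but $L$ need not be compact.

\begin{proposition}\label{prop:hull}
There is a closed connected subgroup $G'\supset\Gamma$ such that multiplication $G'\times U\to G$ is a diffeomorphism.
\end{proposition}

\begin{proof}
We use three properties.
\begin{enumerate}
\item[(i)] The Zariski closure of $\Ad\Gamma$ contains $\Ad G$.
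\item[(ii)] The algebra $\mf a$ is diagonalizable on $\mf g$, with centralizer $\mf g_0=\mf a+\mf c+\mf u$.
\item[(iii)] The group $U$ acts freely, properly and cocompactly on $\Gamma\backslash G$.
\end{enumerate}

\emph{Step 1: the nilradical.} Let $\mathrm{Nil}\subset\mathrm{Rad}$ be the nilradical and radical of $G$. The group $\Gamma\cap\mathrm{Nil}$ is a cocompact lattice in a unique connected subgroup $N\subset\mathrm{Nil}$. By (i), $N$ is normal in $G$. Its orbits in $\Gamma\backslash G$ are compact, so $N\cap U=1$ by (iii). Properties (i)--(iii) pass to $G/N$, and a subgroup $G'$ for $G/N$ pulls back to one for $G$. Repeating this, we may assume that $\Gamma\cap\mathrm{Nil}=1$.

\emph{Step 2: the semisimple quotient.} Write $G/\mathrm{Rad}=S\times K$, where $K$ is compact and $S$ has no compact factors. By Auslander's theorem \cite[Theorem 8.24]{Ra}, the closure of the image of $\Gamma$ in $S\times K$ has solvable identity component. This component is normal by (i), so the image is discrete. Hence the image in $S$ is discrete. Its normalizer is discrete as well, again by (i). So the image $\Gamma_S$ of $\Gamma$ in $\Ad S$ is discrete.

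Let $R$ be the kernel of $G\to\Ad S$. The image of $\mf g_0$ in $\mf s$ is the centralizer of a diagonalizable subalgebra, so it is reductive in $\mf s$. The image of $\mf u$ is an ideal of it consisting of nilpotent elements, so it is zero. Thus $U\subset R$. By (iii), $\Gamma_S$ is cocompact and $(\Gamma\cap R)\backslash R/U$ is compact. By (ii), $\mf a$ acts nontrivially on each simple factor of $\mf s$.

Suppose that $\Gamma_S$ projected discretely to a simple factor of real rank one. Then $X$ would map equivariantly onto the geodesic flow of a compact locally symmetric orbifold. Some $Y_H$ would then not be a single orbit, which is impossible. So $\Gamma_S$ is commensurable with a product, possibly empty, of irreducible lattices in groups of rank at least two. By Margulis' vanishing theorem \cite[Chapter IX]{Ma}, such lattices have no first cohomology in finite dimensional real representations. Hence
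\begin{equation}\label{eq:H1}
H^1(\Gamma_S,E)=0\quad\text{for every finite dimensional orthogonal representation }E.
\end{equation}

\emph{Step 3: the weights of $\mf r$.} The image of $\Gamma\cap R$ in $Z(S)\times K$ is discrete, so it has finite commutator subgroup. The closure of its projection to $K$ therefore has abelian identity component, which is trivial by (i). So the elements of $\Gamma\cap R$ which project trivially to $K$ form a subgroup $\Gamma_0$ of finite index.

Commutators of $\Gamma_0$ with $\Gamma$ lie in $[G,G]\cap\mathrm{Rad}\subset\mathrm{Nil}$. So $\Gamma_0$ is central in $\Gamma$. By (i), $\Gamma_0$ acts trivially on $\mf g/\mf z$, where $\mf z$ is the center of $\mf g$. Now $U$ fixes $\mf a$, and $\Gamma_0\backslash R/U$ is compact. So each element of $\mf a$ has a bounded $R$-orbit in $\mf g/\mf z$. A vector of nonzero weight in $\mf r$ would produce an unbounded orbit. Therefore $\mf r\subset\mf g_0$.

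It follows that $[\mf g_\lambda,\mf r]\subset\mf g_\lambda\cap\mf r=0$ for $\lambda\neq0$. The images of these weight spaces generate $\mf s$, so $G=S\times R^\circ$.

\emph{Step 4: splitting off $U$.} The group $\Gamma$ acts on $\mf r/\mf z$ through $\Gamma/\Gamma_0$, which maps onto $\Gamma_S$ with finite kernel. It acts by elements of $\Ad L$, so it preserves a flag with orthogonal quotients. By \eqref{eq:H1} this flag splits, and $\Gamma$ preserves an inner product. By (i), so does $G$. Hence the unipotent group $U$ acts trivially, which means $[\mf u,\mf r]\subset\mf z$.

Put $\mf r'=\mf r\cap(\mf a+\mf c)$, so that $\mf r=\mf r'+\mf u$. The algebra $\mf r'$ is reductive and its elements act semisimply. So $[\mf r',\mf u]=0$. Thus $G=S\times K\times N'$, where $N'$ is nilpotent and contains $U$. By Steps 1 and 2, $\Gamma$ embeds as a discrete subgroup of $S\times K$. By (iii), this subgroup is cocompact and $N'=U$.

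Let $\chi:\Gamma\to\R$ be a homomorphism. Composing $\chi$ with the return cocycle of a bounded fundamental domain, and integrating, gives a measurable homomorphism $S\times K\to\R$. This must vanish. It agrees with $\chi$ on $\Gamma_0$, whose image in $S\times K$ is central. So $\chi$ factors through $\Gamma_S$, and $\chi=0$ by \eqref{eq:H1}. The projection of $\Gamma$ to the unipotent group $U$ is therefore trivial. Take $G'=S\times K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
By Proposition~\ref{prop:hull}, the compact manifold $P/U$ is $\Gamma\backslash G'$. The subalgebra $\mf g'\cap\mf g_0$ maps isomorphically onto $\mf g_0/\mf u=\mf a\oplus\mf c$. So the commuting actions of $A$ and $C=L/U$ on $P/U$ are by right translations of $G'$. Divide $G'$ by the discrete kernel of its action. The second action is then that of a compact subgroup $M$, and our finite cover of $X$ is $\Gamma\backslash G'/M$.
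\end{proof}

\part{Applications}

\section{Proofs of the corollaries}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
One direction is Theorem~\ref{thm:main}. Conversely, on a compact orbit of an algebraic action, a return map is the adjoint action of a translation composed with that of a commuting element of $M$. So the exponents do not depend on the orbit. They are unchanged by finite covers.
\end{proof}

The spaces $Y_H$ are defined for any action, so we may use them below.

\begin{proof}[Proof of Corollary~\ref{cor:unip}]
Let $H=\ker\alpha$. By hypothesis, $Y_H$ is a single orbit. For $b\in A$, the singular values of $Db$ on each quotient of the flag of $E^\alpha$ are continuous $H$-invariant functions. So they are functions on $Y_H$. Any two compact orbits contain points with the same image in $Y_H$, and hence have the same exponents on $E^\alpha$. Apply Theorem~\ref{thm:main}.
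\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
The volume is ergodic and has full support, so the action is cone transitive \cite[Section 4]{SV}. Fix $\alpha$, and let $h\in\ker\alpha$ be exponentially mixing. There are elements arbitrarily close to $h$ which contract $E^\alpha$, and others which expand it. So $\|D(Nh)^{\pm1}|_{E^\alpha}\|=e^{o(N)}$, uniformly on $X$.

Let $p,q$ be periodic and $b\in A$. Since $E^\alpha$ is H\"older, there is $C$ such that moving the base point by at most $e^{-Cn}$ changes the singular values of $D(nb)|_{E^\alpha}$ by a bounded factor. Apply exponential mixing to bump functions. This gives $N=O(n)$ and a point $x$ within $e^{-Cn}$ of $p$, such that $(Nh)\cdot x$ is within $e^{-Cn}$ of $q$.

As $Nh$ commutes with $nb$, the singular values of $D(nb)|_{E^\alpha}$ at $p$ and $q$ agree up to a factor $e^{o(n)}$. So the action has constant exponents. The kernel of a smooth rank one factor would be a wall without a dense orbit, and there is none. Apply Theorem~\ref{thm:main}.
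\end{proof}

\end{document}
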